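\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Barlow's Conjecture for Elliptic Diffusions]
{Barlow's Conjecture for Elliptic It\^o Diffusions with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the filtration of every Markov solution of a stochastic
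differential equation with measurable, locally bounded and locally uniformly
elliptic coefficients carries no Walsh Brownian motion with three rays, and gains at
most one event immediately after any honest time. The same is shown for diffusions in
divergence form with coefficients of vanishing mean oscillation. The proof consists in
resampling the path between grid times, blowing up a spider martingale at its vertex,
and excluding the limit by a boundary point argument.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the amount of information that a diffusion reveals
immediately after a last exit time. Let $(\F_t)$ be a filtration satisfying the usual
conditions. A random time $L$ is \emph{honest} if, for every $t$, it agrees on
$\{L<t\}$ with an $\F_t$-measurable variable. The $\sigma$-fields $\F_L$ and $\F_{L+}$
are generated by the variables $H_L$ with $H$ optional and $H$ progressive,
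respectively.\footnote{On $\{L=\infty\}$ both are taken to coincide with $\F_\infty$.
Identities between $\sigma$-fields are understood up to null sets.} If $L$ is the last
zero of a Brownian motion before time~$1$, the sign of the following excursion is
measurable for $\F_{L+}$, but not for $\F_L$. Barlow conjectured (see \cite{BPY,BEKSY})
that a Brownian filtration never splits into more than two parts:
\begin{equation}\label{eq:B}\tag{B}
 \text{for every honest $L$ there is an event $\Gamma$ with }
 \F_{L+}=\F_L\vee\sigma(\Gamma).
\end{equation}
In particular, given the path up to its last exit from a closed set, there are at most
two components of the complement which it can enter.

Property~\eqref{eq:B} is tied to processes on the star graph with three rays, the
\emph{tripod}
\[
 \T:=\big\{m\in[0,\infty)^3:\ \text{at most one coordinate of $m$ is non-zero}\big\}.
\]
A \emph{spider martingale} (cf.~\cite{Yor,BEKSY}) is a c\`adl\`ag $\T$-valued process
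$M$ for which all differences $M^i-M^j$ are martingales. The main example comes from a
Walsh Brownian motion $Z$ with at least three rays of weights $p_i>0$, for which one
takes $M^i=p_i^{-1}|Z|\,\one_{\{Z\in\text{ray }i\}}$. Tsirelson~\cite{Tsi} proved that
a Brownian filtration carries no such Walsh Brownian motion. Barlow, \'Emery, Knight,
Song and Yor~\cite{BEKSY} extended his argument to spider martingales and
deduced~\eqref{eq:B} for Brownian filtrations.

We ask whether these results hold for all elliptic diffusions, that is, for the Markov
solutions of
\begin{equation}\label{eq:sde}
 dX_t=\sigma(t,X_t)\,dW_t+b(t,X_t)\,dt .
\end{equation}
They pass from Brownian filtrations to strong solutions, and they survive equivalent
changes of measure and continuous, strictly increasing time changes. This covers
Lipschitz diffusion coefficients and time-homogeneous equations on the line. The proofs
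in \cite{Tsi,BEKSY} rest on two copies of the process which are driven by not quite
perfectly correlated noises and still stay close to each other. For rough $\sigma$
there is no such stability to rely on. Strong solutions need not exist for continuous
$\sigma$~\cite{Bar}, and for measurable $\sigma$ even uniqueness in law can
fail~\cite{Nad}. To our knowledge, the question has been open already for H\"older
continuous $\sigma$ in dimension $d\geq3$, and for the diffusions of Stroock and
Varadhan.

Tsirelson's corollary on triple points of harmonic measure has since received an
analytic proof by Tolsa and Volberg~\cite{TV}; see Azzam and Mourgoglou~\cite{AM} for
such blow-up methods in divergence form. These works deal with fixed domains. They do
not yield~\eqref{eq:B}, in which $L$ may depend on the whole path in an arbitrary way.

We answer the question without any regularity or uniqueness assumption
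on~\eqref{eq:sde}:

\begin{theorem}\label{thm:main}
Let $(X_t)_{t\geq0}$ be a continuous process in $\R^d$, $d\geq1$, with arbitrary
initial law, and let $(\F_t)$ be the usual augmentation of its natural filtration.
Assume one of the following:
\begin{enumerate}[label=(\roman*)]
\item\label{it:nondiv} $X$ has the simple Markov property and is a weak solution
of~\eqref{eq:sde}, where the $d\times d$ matrix $\sigma$ and the vector $b$ are Borel,
and $\sigma$, $\sigma^{-1}$, $b$ are locally bounded on $[0,\infty)\times\R^d$.
\item\label{it:div} $X$ is the diffusion generated by
$\frac12\operatorname{div}(a\nabla)$, where $a=a(x)$ is symmetric, bounded, uniformly
elliptic and locally of vanishing mean oscillation.\footnote{That is, the mean
oscillation of $a$ over $B_r(x)$ tends to $0$ with $r$, locally uniformly in $x$. Every
continuous $a$ qualifies.}
\end{enumerate}
Then every spider martingale which starts at the origin vanishes identically. In
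particular, there is no $(\F_t)$-Walsh Brownian motion with three or more rays starting
at its vertex. Moreover, $(\F_t)$ has property~\eqref{eq:B}.
\end{theorem}

Markov solutions as in~\ref{it:nondiv} exist whenever $\sigma$, $\sigma^{-1}$ and $b$
are bounded, by Krylov's selection method~\cite{Kr73}. Neither the Markov property nor
the ellipticity can be dropped, see Remark~\ref{rem:sharp}. The theorems of
\cite{Tsi,BEKSY} are not used below, so the case $X=W$ gives a new proof of them.

\section{Proof Approach}\label{sec:approach}

Let $M$ be a spider martingale. Each $M^i=(M^i-M^j)^+$, $j\neq i$, is a non-negative
submartingale. As the differences are martingales, the three Doob--Meyer
decompositions share one increasing process $A$ with $A_0=0$:
\[
 M^i-A\ \text{ is a martingale for } i=1,2,3 .
\]
We call $A$ the \emph{local time} of $M$. Our goal is to show that $A=0$.

The first difficulty is that $M_t$ is an arbitrary functional of the path. In
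section~\ref{sec:resampling} we cut the path at the points of a fine grid and
concatenate fresh bridges in place of the old pieces. Comparing the two resulting
copies of $M$ shows that, on a short time interval and given the past, the rays which
are initially empty are nearly functions of the current position of $X$. The total
error is negligible in comparison with the local time.

If $A\neq0$, a blow-up then produces a deterministic map from space-time into $\T$
whose coordinate differences are caloric. The second difficulty is that unique
continuation, which would exclude such a map at once, is not available for measurable
coefficients. We replace it by Hopf's lemma in section~\ref{sec:caloric}. The blow-up
is carried out in section~\ref{sec:blowup}. It needs two stages, because the initially
occupied ray only becomes accessible after the process has been restarted on another
ray.

We now list the properties of $X$ which enter the argument. For $\Lambda\geq1$ put
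\[
 \cL^+\phi:=\partial_t\phi+\sup_a\tr(aD^2\phi),\qquad
 \cL^-\phi:=\partial_t\phi+\inf_a\tr(aD^2\phi),
\]
where $a$ runs over the symmetric matrices with eigenvalues in
$[\Lambda^{-1},\Lambda]$. A continuous function $u$ on an open set is a
\emph{subsolution} if $\cL^+\phi\geq0$ at every local maximum of $u-\phi$, for all
smooth $\phi$. It is a \emph{supersolution} if $\cL^-\phi\leq0$ at every local minimum
of $u-\phi$. We write $\cS_\Lambda$ for the class of functions which are both. Let
$\osc(Y;I)$ be the diameter of $\{Y_t:t\in I\}$, and let $X^R$ be the process $X$
stopped at
\[
 \tau_R:=R\wedge\inf\{t\geq0:|X_t|\geq R\}.
\]

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} For $t>0$ and bounded Borel $g$ there is a continuous function $P_tg$
on $[0,t)\times\R^d$, linear in $g$ and non-negative for $g\geq0$, such that
$\E(g(X_t)\,|\,\F_s)=P_tg(s,X_s)$ for all $s<t$.

\item\label{A2} For every $R$ there is $C$ such that, for $s\geq0$ and $0<\delta\leq1$,
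\[
 \E\big(\exp\big(\delta^{-1/2}\osc(X^R;[s,s+\delta])\big)\,\big|\,\F_s\big)\leq C .
\]

\item\label{A3} For all $R,K,\eta>0$ there is $c>0$ such that, for $s\leq R$,
$|y|\leq R$ and $0<\delta\leq1$,
\[
 \PP\big(|X_{s+\delta}-y|<\eta\sqrt\delta\,\big|\,\F_s\big)\geq c
 \quad\text{on }\{|X_s-y|\leq K\sqrt\delta\}.
\]

\item\label{A4} Let $(s_n,x_n)$ be bounded and $\delta_n\to0$, and define
\[
 T_ng(r,y):=P_{s_n+\delta_n}g\big(s_n+r\delta_n,\ x_n+\sqrt{\delta_n}\,y\big).
\]
Then there is $\Lambda$ such that the following holds for all $q\in[0,1)$ and all
sequences of bounded Borel functions $g_n$, with respect to locally uniform convergence
on $(q,1)\times\R^d$. Every subsequential limit of $(T_ng_n)$ belongs to $\cS_\Lambda$.
If $g_n\geq0$ and $T_ng_n(q,y_n)$ is bounded for some bounded sequence $(y_n)$, then
$(T_ng_n)$ is relatively compact.
\end{enumerate}

These properties are verified for the processes of Theorem~\ref{thm:main} in
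section~\ref{sec:completing}.

\section{Resampling the Path between Grid Times}\label{sec:resampling}

In this section we only use that $X$ is continuous and Markov with respect to $(\F_t)$,
which is part of~\ref{A1}. Conditioning cylinder functions on $\F_t$ then shows that
every $\F_t$-measurable variable is a.s.\ a Borel function of $(X_s)_{s\leq t}$.

For a spider martingale $M$ and $s<t$, define
\[
 \overline M{}^j_{s,t}:=\E\big(M^j_t\,\big|\,\F_s\vee\sigma(X_t)\big),\qquad
 e(s,t):=\sum_{j=1}^3\big|M^j_t-\overline M{}^j_{s,t}\big|\,\one_{\{M^j_s=0\}} .
\]

\begin{lemma}\label{lem:local}
For every $T>0$ there is a function $\omega$ with $\omega(0+)=0$ such that
\[
 \sum_k\E\,e(s_k,t_k)\leq\omega(\delta)
\]
for every finite family of non-overlapping intervals $[s_k,t_k]\subseteq[0,T]$ of
length at most~$\delta$.
\end{lemma}

The idea of following the distance between two copies of $M$ is
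Tsirelson's~\cite{Tsi}. Copies which are conditionally independent given a driving
Brownian motion were studied in~\cite{HA}. We condition on a finite skeleton of $X$
instead.

\begin{proof}
After adding intervals, we may assume that we are given a partition
$0=t_0<\dots<t_n=T$ of mesh at most $\delta$. Let
$\G:=\sigma(X_{t_0},\dots,X_{t_n})$. Enlarge the probability space by independent
uniform variables $U=(U_k)$, independent of~$X$. Let $X'$ be the process whose piece on
$[t_k,t_{k+1}]$ is sampled, by means of $U_k$, from the conditional law of the same
piece of $X$ given $(X_{t_k},X_{t_{k+1}})$. By the Markov property, $X$ and $X'$ are
conditionally independent and identically distributed on $[0,T]$ given $\G$.

We write $M_k:=M_{t_k}$, and a prime indicates that a functional of $X$ is evaluated
at~$X'$. The $\sigma$-field $\cH_k:=\F_{t_k}\vee\sigma(X'_s,s\leq t_k)$ is contained in
$\F_{t_k}\vee\sigma(U)$. Therefore $(M^i_k-M^j_k)_k$ is an $(\cH_k)$-martingale, and by
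symmetry so is $(M'^i_k-M'^j_k)_k$. Put
\[
 D_k:=\sum_{i=1}^3|M^i_k-M'^i_k|,\qquad
 \Delta_k:=\E(D_{k+1}\,|\,\cH_k)-D_k .
\]
Then
\begin{equation}\label{eq:total}
 \sum_k\E\Delta_k\leq\E D_n\leq2\sum_{i=1}^3\E\big|M^i_T-\E(M^i_T\,|\,\G)\big|
 \leq\e(\delta),
\end{equation}
where $\e(\delta)$ does not depend on the partition and $\e(0+)=0$. Indeed, $M^i_T$ can
be approximated in $L^1$ by bounded continuous functions of finitely many values
of~$X$, and the paths of $X$ are uniformly continuous on $[0,T]$.

Let $\{i,j,l\}=\{1,2,3\}$ and $N_k:=(M^i_k-M^l_k)-(M'^i_k-M'^l_k)$. On the event
$\{M^j_k=M'^j_k=0\}$, both points lie on the line formed by the rays $i$ and $l$, so
$D_k=|N_k|$. Moreover, $D_{k+1}\geq|N_{k+1}|+|M^j_{k+1}-M'^j_{k+1}|$ always holds. As
$N$ is a martingale, we obtain
\begin{equation}\label{eq:drift}
 \E\big(|M^j_{k+1}-M'^j_{k+1}|\,\big|\,\cH_k\big)\leq\Delta_k
 \quad\text{on }\{M^j_k=M'^j_k=0\}.
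\end{equation}
Let $\lambda_k:=\E(A_{t_{k+1}}-A_{t_k}\,|\,\F_{t_k})$. On the event
in~\eqref{eq:drift} we have $\lambda_k=\E(M^j_{k+1}|\cH_k)$ and
$\lambda'_k=\E(M'^j_{k+1}|\cH_k)$. Two points cannot occupy three rays, so these events
cover the whole space as $j$ varies. Hence
\begin{equation}\label{eq:lambda}
 |\lambda_k-\lambda'_k|\leq\Delta_k\quad\text{a.s.}
\end{equation}

Fix $j$ and $k$, and write
\[
 Z:=\{M^j_k=0\},\qquad p:=\PP(Z\,|\,\G),\qquad
 \xi:=M^j_{k+1}-\overline M{}^j_{t_k,t_{k+1}} .
\]
By the Markov property $p$ is $\F_{t_k}$-measurable, and conditional independence gives
$\PP(Z'\,|\,X)=\PP(Z\,|\,X')=p$. The $\sigma$-field
$\mathcal K:=\F_{t_k}\vee\sigma(X'_s,s\leq t_{k+1})$ lies between
$\F_{t_k}\vee\sigma(X_{t_{k+1}})$ and $\F_{t_k}\vee\sigma(X_{t_{k+1}},U)$, and
$M'^j_{k+1}$ is $\mathcal K$-measurable. Thus
\[
 \xi=(M^j_{k+1}-M'^j_{k+1})-\E\big(M^j_{k+1}-M'^j_{k+1}\,\big|\,\mathcal K\big).
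\]
Since $Z\cap Z'\in\cH_k\subseteq\mathcal K$, inequality~\eqref{eq:drift} yields, for
any $\eta>0$,
\[
 \eta\,\E(|\xi|;\,Z,\,p>\eta)\leq\E(|\xi|\,p;\,Z)=\E(|\xi|;\,Z\cap Z')
 \leq2\,\E\Delta_k .
\]
On the remaining event $Z\cap\{p\leq\eta\}\in\F_{t_k}$ we use~\eqref{eq:lambda}:
\begin{align*}
 \E(|\xi|;\,Z,\,p\leq\eta)
 &\leq2\,\E(M^j_{k+1};\,Z,\,p\leq\eta)=2\,\E(\lambda_k;\,Z,\,p\leq\eta)\\
 &\leq2\,\E\Delta_k+2\,\E(\lambda'_k\,p;\,p\leq\eta)
 \leq2\,\E\Delta_k+2\eta\,\E\lambda_k .
\end{align*}
Summing over $j$ and $k$ and applying~\eqref{eq:total}, we arrive at
\[
 \sum_k\E\,e(t_k,t_{k+1})\leq6(1+\eta^{-1})\,\e(\delta)+6\eta\,\E A_T .
\]
The infimum of the right-hand side over $\eta>0$ is the required $\omega(\delta)$.
\end{proof}

\section{Excluding Caloric Maps into the Tripod}\label{sec:caloric}

This section is deterministic. We use the interior H\"older estimate of Krylov and
Safonov~\cite{KS}, in the viscosity form of Wang~\cite{Wang}: if $v\in\cS_\Lambda$ on
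$(s,s+r^2)\times B_r(x)$, then
\begin{equation}\label{eq:hoelder}
 \big|v(s+\tfrac{r^2}2,y)-v(s+\tfrac{r^2}2,y')\big|
 \leq C\Big(\frac{|y-y'|}r\Big)^{\alpha_0}\sup|v|,\qquad y,y'\in B_{3r/4}(x),
\end{equation}
with $C,\alpha_0>0$ depending only on $d$ and $\Lambda$.

We also need two direct consequences of the definitions. First, if $v$ is a subsolution
and $\phi$ is smooth with $\cL^+\phi\leq0$, then $\phi-v$ is a supersolution. Second,
let $D\subseteq\{t>t_1\}$ be bounded and open, let $w\in C(\overline D)$ be a
supersolution in $D$, and let $\psi$ be smooth with $\cL^-\psi\geq0$ in $D$. If
$w\geq\psi$ on $\partial D\cap\{t>t_1\}$, then $w\geq\psi$ on $\overline D$, because
$w-\psi+\e/(t-t_1)$ has no local minimum in $D$ for $\e>0$. We refer to this as
\emph{comparison}.

A \emph{tube} is a set $\{(t,x):t_1<t<t_2,\ |x-y(t)|<\rho(t)\}$, where $y$ and $\rho>0$
are affine on $[t_1,t_2]$. The following is a standard form of Hopf's lemma.

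\begin{lemma}\label{lem:tube}
Let $D$ be a tube for which $\int_{t_1}^{t_2}\rho^{-2}dt$, $\rho|y'|$ and $\rho|\rho'|$
are at most~$N$. Let $w\in C(\overline D)$ be a non-negative supersolution in $D$ with
$w\geq m\geq0$ at time $t_2$. Then
\[
 w(t,x)\geq c\,m\Big(1-\frac{|x-y(t)|}{\rho(t)}\Big)\quad\text{on }\overline D,
\]
with $c=c(d,\Lambda,N)>0$.
\end{lemma}

\begin{proof}
Put $\xi:=1-|x-y(t)|^2/\rho(t)^2$, $f(\xi):=(e^{\alpha\xi}-1)/(e^\alpha-1)$ and
\begin{equation}\label{eq:barrier}
 \psi:=\chi(t)f(\xi),\qquad \chi(t):=\exp\Big(-\beta\int_t^{t_2}\rho(s)^{-2}ds\Big).
\end{equation}
We have $|D\xi|^2=4(1-\xi)\rho^{-2}$, $D^2\xi=-2\rho^{-2}I$ and
$\partial_t\xi\geq-4N\rho^{-2}$, so that
\[
 \cL^-\psi\geq\chi\rho^{-2}\Big(\beta f(\xi)
 +f'(\xi)\big(4\alpha\Lambda^{-1}(1-\xi)-4N-2d\Lambda\big)\Big).
\]
Choose $\alpha$ so large that this is positive for $\xi\leq\frac12$, and then $\beta$
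so large that it is positive for $\xi\geq\frac12$. Comparison gives $w\geq m\psi$,
which implies the claim.
\end{proof}

\begin{lemma}\label{lem:tripod}
Let $J$ be an open interval and $u\colon J\times\R^d\to\T$ be continuous, with
$u_i-u_j\in\cS_\Lambda$ for all $i,j$. Then at least two of the functions
$u_1,u_2,u_3$ vanish identically.
\end{lemma}

The last step of the proof adapts the iteration behind Krylov's boundary gradient
estimate~\cite{Kr83}.

\begin{proof}
Suppose not. By continuity, and after relabeling and translating, there are $t_1<t_0$
and $x_1$ with $u_1(t_0,0)>0$ and $u_1(t_1,x_1)=0$. Choose $\rho_0,K>0$ such that
$u_1(t_0,\cdot)>0$ on $\overline B_{\rho_0}(0)$ and such that
$\rho(t):=\rho_0+K(t_0-t)$ satisfies $\rho(t_1)>|x_1|$. Put
\[
 \zeta(t,x):=|x|-\rho(t).
\]
Let $t_*\in[t_1,t_0)$ be the last time before $t_0$ at which $u_1$ has a zero
$z_*=(t_*,x_*)$ in $\{\zeta\leq0\}$. In the tube $D:=\{t_*<t<t_0,\ \zeta<0\}$ we have
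$u_1>0$. Hence $u_2=u_3=0$ on $\overline D$, and $u_1=u_1-u_2$ is a supersolution in
$D$. Lemma~\ref{lem:tube} gives
\begin{equation}\label{eq:hopf}
 u_1\geq c\,|\zeta|\quad\text{on }\overline D .
\end{equation}
In particular, $\zeta(z_*)=0$.

From now on $r>0$ is small, and the constants $c,C>0$ do not depend on $r$. Let
\begin{gather*}
 Q_r:=[t_*,t_*+r^2]\times\overline B_r(x_*),\qquad Q_r^+:=Q_r\cap\{\zeta>0\},\\
 t_r:=t_*+\frac{r^2}2,\qquad x_r^\pm:=x_*\pm\frac r2\,\frac{x_*}{|x_*|}.
\end{gather*}
Then $|\zeta|\leq2r$ on $Q_r$, and $\pm\zeta\geq r/4$ on
$\{t_r\}\times\overline B_{r/8}(x_r^\pm)$.

\emph{Step 1: $u_2$ and $u_3$ grow at least linearly.} Let $j\in\{2,3\}$ and
$m:=\max_{Q_r}u_j$. The supersolution $w:=u_1-u_j+m$ satisfies $w\geq u_1\geq0$ on
$Q_r$, and $w(z_*)=m$. By~\eqref{eq:hopf}, $w\geq cr$ on
$\{t_r\}\times\overline B_{r/8}(x_r^-)$. Applying Lemma~\ref{lem:tube} to the tube of
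radius $r/8$ whose axis joins $z_*$ to $(t_r,x_r^-)$, we get
\begin{equation}\label{eq:lower}
 \max_{Q_r}u_j\geq cr,\qquad j=2,3 .
\end{equation}

\emph{Step 2: they grow at most linearly.} Let $v:=u_2-u_3$, so that $u_2=v^+$ and
$u_3=v^-$. For large $\gamma$, the function $\phi:=1-e^{-\gamma\zeta}$ satisfies
\[
 \cL^+\phi\leq\gamma e^{-\gamma\zeta}
 \Big(K+\frac{(d-1)\Lambda}{|x|}-\frac\gamma\Lambda\Big)\leq-1
\]
in a neighborhood of $z_*$, and $c\zeta\leq\phi\leq C\zeta$ on $Q_r^+$. Fix a small
$r_1>0$. For a point $(t',x')$ near $z_*$ with $t'\geq t_*$ and $\zeta(t',x')=0$,
consider
\[
 \Psi:=C\big((2d\Lambda+1)\phi+|x-x'|^2+t-t'\big)
\]
on the set $\{t'<t<t'+r_1^2,\ |x-x'|<r_1,\ \zeta>0\}$. There $\cL^+\Psi\leq0$. Since
$v=0$ where $\zeta=0$, we have $|v|\leq\Psi$ on the part of the boundary with $t>t'$,
provided that $Cr_1^2$ exceeds the local bound of $|v|$. By comparison, $|v|\leq\Psi$
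on the closure. Given $(t',x)\in Q_r^+$, we use this with $x':=\rho(t')x/|x|$, for
which $|x-x'|=\zeta(t',x)$, and obtain $|v|\leq C\phi$ on $Q_r^+$. Together
with~\eqref{eq:lower}, this shows that
\begin{equation}\label{eq:slopes}
 c\leq\mu_j(r):=\sup_{Q_r^+}\frac{u_j}\phi\leq C,\qquad j=2,3 .
\end{equation}

\emph{Step 3: one of the two slopes drops at each scale.} Suppose that
$v(t_r,x_r^+)\leq0$; otherwise exchange the indices $2$ and $3$. The function
$w:=\mu_2(r)\phi-v$ is a non-negative supersolution in the interior of $Q_r^+$. As
$|v|\leq Cr$ on $Q_r$, the estimates \eqref{eq:hoelder} and~\eqref{eq:slopes} provide
$\kappa\in(0,\frac18)$, independent of $r$, with
\[
 w\geq cr\quad\text{on }\{t_r\}\times\overline B_{\kappa r}(x_r^+).
\]
Let $(t,x)\in Q^+_{\kappa r/2}$, $n:=x/|x|$ and $y:=(\rho(t)+\kappa r)n$. Then
$|x-y|=\kappa r-\zeta(t,x)$. Since $x_r^+\cdot n\geq\rho(t)+r/2-Cr^2$, both
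$B_{\kappa r}(y)$ and $B_{\kappa r}(x_r^+)$ lie in the convex set
$\{x'\in B_r(x_*):x'\cdot n>\rho(t)\}$. As $\rho$ is decreasing, the tube of radius
$\kappa r$ whose axis joins $(t,y)$ to $(t_r,x_r^+)$ is contained in $Q_r^+$.
Lemma~\ref{lem:tube} yields
\[
 w(t,x)\geq c\,\zeta(t,x)\geq c_0\,\phi(t,x),
\]
with $c_0>0$ independent of $r$ and $(t,x)$. Thus $v\leq(\mu_2(r)-c_0)\phi$ on
$Q^+_{\kappa r/2}$. As $\mu_2(\kappa r/2)>0$, it follows that
$\mu_2(\kappa r/2)\leq\mu_2(r)-c_0$.

Both $\mu_j$ are non-decreasing in $r$. Hence $\mu_2+\mu_3$ loses at least $c_0$
whenever $r$ is replaced by $\kappa r/2$, which eventually
contradicts~\eqref{eq:slopes}.
\end{proof}

\section{Blowing Up at the Vertex}\label{sec:blowup}

We combine the two preceding sections to obtain the following criterion:

\begin{theorem}\label{thm:criterion}
If the continuous process $X$ satisfies \ref{A1}--\ref{A4}, then the local time of
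every spider martingale in its filtration vanishes.
\end{theorem}

The proof occupies the rest of this section. Assume that the local time $A$ of $M$ does
not vanish. After stopping $M$ at $\tau_R$ for a large $R$, we may suppose that $A$ is
constant after $\tau_R$ and that $\ell:=\E A_{\tau_R}\in(0,\infty)$.

\subsection{Discarding the Irregular Times}
The measure $dA$ may be carried by exceptional times of the path, so we need an
oscillation bound which is valid at all times. Put $h_m:=4^{-m}$ and $X^R_t:=X_0$ for
$t<0$. Given $K$, we call $t$ \emph{$m$-regular} if
\[
 \osc\big(X^R;[t-2h_m,t]\big)\leq K\sqrt{h_m}.
\]

\begin{lemma}\label{lem:regular}
There is $K$ such that
\[
 \limsup_{m\to\infty}\ \E\int_{(h_m,R]}\one_{\{t\text{ is $m$-regular}\}}\,dA_t
 \geq\frac\ell2 .
\]
\end{lemma}

\begin{proof}
For $N\geq1$ and $t'\in h_N\mathbb Z\cap[0,R]$, consider the consecutive intervals
\[
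 J_j:=[t'-h_j,\,t'-h_{j+1}]\quad(0\leq j<N),\qquad J_N:=[t'-h_N,\,t'+h_N],
\]
and put $\xi_j:=2^j\osc(X^R;J_j)$. Successive conditioning and~\ref{A2} give
$\E\exp(\frac12\sum_j\xi_j)\leq C^{N+1}$. There are at most $R4^N+1$ points $t'$. By
the Borel--Cantelli lemma there is a constant $C_1$ such that, a.s.\ for all large $N$,
we have $\sum_j\xi_j\leq C_1N$ for every $t'$.

Given $t\in[0,R]$, choose $t'$ with $t'\leq t<t'+h_N$. For $1\leq m\leq N$, the
interval $[t-2h_m,t]$ is covered by the $J_j$ with $j\geq m-1$. Hence
\[
 \sum_{m=1}^N2^m\osc\big(X^R;[t-2h_m,t]\big)\leq4\sum_{j=0}^N\xi_j\leq4C_1N .
\]
With $K:=8C_1$, every $t\in[0,R]$ is therefore $m$-regular for at least half of the
$m\leq N$. Integrate with respect to $dA$, apply Fatou's lemma to the averages over
$m\leq N$, and note that $\E A_{h_m}\to0$.
\end{proof}

\subsection{Selecting an Interval and an Event}
Choose $m_n\to\infty$ such that the expectation in Lemma~\ref{lem:regular} is at least
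$\ell/3$ for $m=m_n$. We suppress $n$ where possible and write $h:=h_{m_n}$,
$\delta:=3h$. For integers $1\leq k\leq R/h$, let
\begin{gather*}
 [s_k,t_k]:=[(k-1)h,\,(k+2)h],\qquad l_k:=A_{t_k}-A_{s_k},\\
 w_k:=\int_{(kh,(k+1)h]}\one_{\{t\text{ is $m_n$-regular}\}}\,dA_t .
\end{gather*}
Then $\sum_k\E w_k\geq\ell/3$ and $\sum_k\E l_k\leq3\ell$.

A non-negative integrable $\F_s\vee\sigma(X_t)$-measurable variable can be approximated
in $L^1$ by variables of the form
\begin{equation}\label{eq:simple}
 \sum_B\one_B\,g^B(X_t),
\end{equation}
where $B$ runs over a finite $\F_s$-measurable partition and the $g^B\geq0$ are bounded
and Borel. Let $G^j_k$ be such an approximation of $\overline M{}^j_{s_k,t_k}$. For each
$k$, refine the three partitions to one countable $\F_{s_k}$-measurable partition with
two further properties: on each cell, two fixed coordinates of $M_{s_k}$ vanish, and
$X_{s_k}$ lies in a fixed open ball of radius $\sqrt\delta$.

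Let $q_0=0,q_1,q_2,\dots$ enumerate the rationals in $[0,1)$, and put
\[
 Y_k:=\sum_{i\geq0}2^{-i}e(s_k+q_i\delta,\,t_k)
 +\sum_{j=1}^3\big|G^j_k-\overline M{}^j_{s_k,t_k}\big| .
\]
The intervals $[s_k,t_k]$ with $k$ in one residue class modulo $3$ do not overlap. By
Lemma~\ref{lem:local}, we can thus choose the $G^j_k$ so that
$\sum_k\E Y_k\leq\ell\e_n$, where $0<\e_n\to0$. It follows that
\[
 \sum_k\E(l_k+Y_k/\e_n)\leq4\ell\leq12\sum_k\E w_k .
\]
Hence there are an index $k$ and a cell $B$ of the $k$-th partition with
\[
 \E(w_k;B)>0\quad\text{and}\quad\E(l_k+Y_k/\e_n;\,B)\leq12\,\E(w_k;B).
\]
Let $x_n$ be the center of the ball attached to $B$. Since $w_k>0$ implies
$s_k<\tau_R$, the points $(s_k,x_n)$ remain bounded as $n\to\infty$. Let $T_n$ and
$\Lambda$ be as in~\ref{A4} for these points and $\delta_n=\delta$.

We now normalize. Put $\PP_n:=\PP(\,\cdot\,|\,B)$, and divide $M$, $A$, $w_k$, $Y_k$
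and the functions $g^B$ by $\E_nw_k$. Parametrize $[s_k,t_k]$ by $r\in[0,1]$, and write
$\hat M_r$, $\hat A_r$, $\hat\F_r$ for the corresponding objects at time
$s_k+r\delta$, as well as $\hat X_r:=(X_{s_k+r\delta}-x_n)/\sqrt\delta$. As
$B\in\hat\F_0$, martingales on this interval remain martingales under $\PP_n$. Relabel
the rays so that $\hat M^2_0=\hat M^3_0=0$ on $B$, and let $g^n_2,g^n_3$ be the
functions which represent $G^2_k,G^3_k$ on $B$. Then $|\hat X_0|<1$ on $B$, and
\begin{gather}
 \E_nw_k=1,\qquad\E_n(\hat A_1-\hat A_0)\leq12,\qquad\E_nY_k\leq12\e_n,
 \label{eq:norm}\\
 \sum_{j=2,3}\E_n\big|\hat M^j_1-g^n_j(X_{t_k})\big|\leq12\e_n.\label{eq:approx}
\end{gather}

\subsection{Passing to the Limit on Two Rays}
For $j=2,3$ put $f^n_j:=T_ng^n_j$. By \ref{A1}, \eqref{eq:norm} and~\eqref{eq:approx},
we have $\E_nf^n_j(0,\hat X_0)\leq12+12\e_n$. So $f^n_j(0,\cdot)$ obeys this bound at
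some point of the unit ball. By~\ref{A4}, we may assume that $f^n_j\to f_j$ locally
uniformly on $(0,1)\times\R^d$. Put $v_n:=f^n_2-f^n_3$ and $v:=f_2-f_3$. Optional
stopping and~\eqref{eq:approx} give
\begin{equation}\label{eq:stop}
 \E_n\big|\hat M^2_\tau-\hat M^3_\tau-v_n(\tau,\hat X_\tau)\big|\leq12\e_n
\end{equation}
for every $(\hat\F_r)$-stopping time $\tau\leq\frac23$.

\begin{lemma}\label{lem:signs}
On $[\frac13,\frac23]\times\overline B_{K+1}(0)$, we have $\max v\geq1$ and
$\min v\leq-1$.
\end{lemma}

\begin{proof}
Let $H:=\inf\{r\geq0:|\hat X_r|\geq K+1\}$ and $\tau:=(H\vee\frac13)\wedge\frac23$. If
$t\in(kh,(k+1)h]$ is $m_n$-regular and $t\leq\tau_R$, then
$\osc(X;[s_k,t])\leq K\sqrt h$, so on $B$ the time $t$ corresponds to some $r<H$. Thus
$w_k\leq\hat A_\tau-\hat A_{1/3}$, and the right-hand side vanishes on
$\{H\leq\frac13\}$. For $j=2,3$ it follows that
\[
 1\leq\E_n\big(\hat A_\tau-\hat A_{1/3};\,H>\tfrac13\big)
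 \leq\E_n\big(\hat M^j_\tau;\,H>\tfrac13\big).
\]
On $\{H>\frac13\}$, the point $(\tau,\hat X_\tau)$ lies in the given compact set. As
$\hat M^2$ and $\hat M^3$ are the positive and negative parts of $\hat M^2-\hat M^3$,
estimate~\eqref{eq:stop} shows that the maxima of $v_n^+$ and $v_n^-$ on this set are
at least $1-12\e_n$. Let $n\to\infty$.
\end{proof}

\subsection{Restarting in Order to Capture the Remaining Ray}
Take two points as in Lemma~\ref{lem:signs}, and a rational $q=q_i>0$ slightly smaller
than the earlier of their times. Then $v$ takes both signs on $(q,1)\times\R^d$, and
$|v(q,\cdot)|\geq\frac12$ on some ball $O$. By~\ref{A3},
$\PP_n(\hat X_q\in O)\geq2c$ with $c>0$ independent of $n$. Whenever
$\hat M^2_q\neq\hat M^3_q$, we have $\hat M^1_q=0$. So~\eqref{eq:stop} with $\tau=q$
shows that, for large $n$,
\[
 B':=B\cap\{\hat X_q\in O,\ \hat M^1_q=0\}\in\hat\F_q
 \quad\text{satisfies}\quad\PP_n(B')\geq c .
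\]
On $B'$ the first ray is empty at time $q$, so it is accounted for in the $i$-th term
of $Y_k$. By~\eqref{eq:norm},
\[
 \E_n\Big(\big|\hat M^1_1-\E\big(\hat M^1_1\,\big|\,\hat\F_q\vee\sigma(X_{t_k})\big)
 \big|;\,B'\Big)\leq12\cdot2^i\e_n,\qquad\E_n(\hat M^1_1;B')\leq12 .
\]
Approximate this conditional expectation, within $\e_n$ in $L^1(\PP_n)$, by a variable
of the form~\eqref{eq:simple} with an $\hat\F_q$-measurable partition. Averaging over
the cells inside $B'$ and using~\eqref{eq:approx}, we find an event $B''\in\hat\F_q$,
$B''\subseteq B'$, of positive probability and a bounded $g^n_1\geq0$ such that, under
$\PP'_n:=\PP(\,\cdot\,|\,B'')$,
\begin{equation}\label{eq:three}
 \E'_n\Big(\hat M^1_1+\frac1{\e_n}\sum_{j=1}^3
 \big|\hat M^j_1-g^n_j(X_{t_k})\big|\Big)\leq C .
\end{equation}
Here $C$ does not depend on $n$.

Put $f^n_1:=T_ng^n_1$. Then $\E'_nf^n_1(q,\hat X_q)$ is bounded, and $\hat X_q\in O$ on
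$B''$. By~\ref{A4}, we may assume that $f^n:=(f^n_1,f^n_2,f^n_3)$ converges locally
uniformly on $(q,1)\times\R^d$ to some $f=(f_1,f_2,f_3)$. As $T_n$ is linear, \ref{A4}
also shows that all differences of the coordinates of $f$ belong to $\cS_\Lambda$.

For $z\in\R^3$, let $\Phi(z)\geq0$ be the difference between the two smallest
coordinates of~$z$. This is a Lipschitz function of the differences $z_j-z_l$, and it
vanishes on $\T$. The differences of the coordinates of $\hat M$ are martingales, so
conditioning~\eqref{eq:three} on $\hat\F_r$ gives
\[
 \E'_n\,\Phi\big(f^n(r,\hat X_r)\big)\leq C'\e_n,\qquad q<r<1 .
\]
By~\ref{A3}, the $\PP'_n$-probability that $\hat X_r$ lies in a given ball is bounded
away from $0$. Hence $\Phi(f)=0$ everywhere on $(q,1)\times\R^d$.

Therefore $u_j:=f_j-\min(f_1,f_2,f_3)$ defines a continuous map into $\T$ whose
coordinate differences lie in $\cS_\Lambda$. Since $u_2-u_3=v$ takes both signs, neither
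$u_2$ nor $u_3$ vanishes identically. This contradicts Lemma~\ref{lem:tripod}, and
Theorem~\ref{thm:criterion} is proved.\qed

\section{Completing the Proof}\label{sec:completing}

It remains to check \ref{A1}--\ref{A4}. In case~\ref{it:nondiv} we are given a single
Markov law, without a transition function or a strong Markov property, so \ref{A1}
requires an argument. We use two known results. For $z=(s,x)$ write
\[
 C(z,r):=[s,s+2r^2)\times B_r(x),\qquad C^+(z,r):=[s+r^2,s+2r^2)\times B_r(x).
\]

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} Let $Y$ be an It\^o process with $Y_s=x$, whose adapted coefficients
$\sigma_t$, $\sigma_t^{-1}$, $b_t$ are bounded by a constant $N$ up to the exit time
$\tau$ of $(t,Y_t)$ from $C(z,r)$, where $r\leq1$. If a Borel set
$\Gamma\subseteq C^+(z,r)$ has at least a quarter of the volume of $C^+(z,r)$, then
\[
 \E\int_s^\tau\one_\Gamma(t,Y_t)\,dt\geq\kappa r^2,\qquad\kappa=\kappa(d,N)>0 .
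\]
This is the occupation time form of the estimate of~\cite{KS}, see
\cite[Section~3]{Kr21}. For $d=1$, adjoin an independent Brownian coordinate.

\item\label{K2} Continuous viscosity solutions of
\begin{equation}\label{eq:pucci}
 \cL^-u-\Lambda|Du|\leq0\leq\cL^+u+\Lambda|Du|
\end{equation}
in a cylinder satisfy interior H\"older estimates in terms of $\sup|u|$. Non-negative
ones satisfy Harnack's inequality $u(t',x')\leq Cu(t,x)$ for $t<t'$. Here $C$ depends
only on $d$, $\Lambda$, the cylinder, and lower bounds for $t'-t$ and for the distances
of the two points from the lateral and terminal boundary. See \cite{Wang,KST}.
\end{enumerate}

\begin{lemma}\label{lem:nondiv}
In case~\ref{it:nondiv} of Theorem~\ref{thm:main}, $X$ satisfies \ref{A1}--\ref{A4}.
\end{lemma}

\begin{proof}
As $\sigma$ is invertible, $W$ is an $(\F_t)$-Brownian motion. The process $X^R$ has
bounded coefficients, so \ref{A2} follows from the exponential martingale inequality.
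For~\ref{A3}, take the tube of radius $\eta\sqrt\delta$ whose axis joins $(s,X_s)$ to
$(s+\delta,y)$, and the function $\psi$ of~\eqref{eq:barrier}. The drift only adds a
bounded amount to the constant $4N+2d\Lambda$ in the proof of Lemma~\ref{lem:tube}.
Hence, for suitable $\alpha,\beta$ depending only on $R,K,\eta$ and the local bounds of
the coefficients, $\psi(t,X_t)$ is a submartingale until the tube is left. The
conditional probability in~\ref{A3} is thus at least $\psi(s,X_s)=e^{-\beta/\eta^2}$.
In particular, the law of $X_t$ has full support for every $t>0$.

We turn to~\ref{A1}. Fix $T>0$ and a bounded Borel $g$, and let $N$ be the c\`adl\`ag
version of $\E(g(X_T)\,|\,\F_t)$. For all but countably many $t<T$ we have $N_t=N_{t-}$
a.s. For these $t$, the variable $N_t$ is a.s.\ a function of $(X_s)_{s\leq t}$, and so
it equals $\E(g(X_T)\,|\,X_t)$ by the Markov property. Conditioning $N$ on $(t,X_t)$
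under $dt\otimes\PP$, we obtain a bounded Borel function $u$ with
\[
 N_t=u(t,X_t)\qquad dt\otimes\PP\text{-a.e. on }[0,T)\times\Omega .
\]
The measure $\nu(dt,dx):=dt\,\PP(X_t\in dx)$ has full support in $[0,T)\times\R^d$.

Choose $\theta=\theta(d)\in(0,1)$ such that, for all $z_0$, $r$ and
$z\in C(z_0,\theta r)$, the closure of $C(z,r)$ lies in $C(z_0,2r)$, and $C^+(z,r)$
covers three quarters of $C^+(z_0,r)$. Let $z_0$ range over a compact subset of
$[0,T)\times\R^d$, and let $r$ be small. Let $m$ and $m+\omega$ be the $\nu$-essential
infimum and supremum of $u$ on $C(z_0,2r)$. After replacing $g$ by $-g$ if necessary,
the set $\Gamma:=\{u\geq m+\omega/2\}$ covers half of $C^+(z_0,r)$ in Lebesgue measure.
It then covers a quarter of $C^+(z,r)$ for all $z\in C(z_0,\theta r)$. By right
continuity, a.s.\ $N_t\geq m$ whenever $(t,X_t)\in C(z_0,2r)$.

Fix $s$. On the event that $z:=(s,X_s)\in C(z_0,\theta r)$, let $\tau$ be the exit time
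from $C(z,r)$. Optional stopping and~\ref{K1}, applied conditionally on $\F_s$, give
\begin{align*}
 r^2(N_s-m)&=\E\Big(\int_{s+r^2}^{s+2r^2}(N_{t\wedge\tau}-m)\,dt\,\Big|\,\F_s\Big)\\
 &\geq\frac\omega2\,\E\Big(\int_s^\tau\one_{\Gamma\cap C^+(z,r)}(t,X_t)\,dt
 \,\Big|\,\F_s\Big)\geq\frac{\kappa\omega}2\,r^2 .
\end{align*}
So the $\nu$-essential oscillation of $u$ on $C(z_0,\theta r)$ is at most
$(1-\kappa/2)\omega$. By iteration, its essential oscillation on $C(z_0,r)$ tends to
$0$ with $r$, locally uniformly in~$z_0$. Every point of $[0,T)\times\R^d$ has
arbitrarily small relative neighborhoods of this form. Hence $u$ agrees $\nu$-a.e.\
with a unique continuous function $P_Tg$, which is linear in $g$ and non-negative for
$g\geq0$. By right continuity, $N_t=P_Tg(t,X_t)$ for all $t<T$. This proves~\ref{A1}.

On each bounded open subset of $(0,T)\times\R^d$, the function $u=P_Tg$
satisfies~\eqref{eq:pucci}, with $\Lambda$ depending only on the local bounds of the
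coefficients. Indeed, suppose that $u-\phi$ has a local maximum at $(t_0,x_0)$, which
we may take to be strict, and that $\cL^+\phi+\Lambda|D\phi|<0$ at this point. In a
small neighborhood $V$ of it, $(u-\phi)(t,X_t)$ is a submartingale by It\^o's formula.
With positive probability, $X_{t_0}$ is so close to $x_0$ that
$(u-\phi)(t_0,X_{t_0})>\max_{\partial V}(u-\phi)$. Stopping at the exit from $V$ gives
a contradiction. The other inequality follows by considering $-g$.

Consequently, the functions $T_ng_n$ of~\ref{A4} satisfy~\eqref{eq:pucci} on
$(0,1)\times B_{1/\sqrt{\delta_n}}(0)$ with one fixed $\Lambda$, and with the gradient
terms multiplied by $\sqrt{\delta_n}$. The compactness in~\ref{A4} follows
from~\ref{K2}. All limits belong to $\cS_\Lambda$, because viscosity inequalities are
stable under locally uniform convergence.
\end{proof}

\begin{lemma}\label{lem:div}
In case~\ref{it:div} of Theorem~\ref{thm:main}, $X$ satisfies \ref{A1}--\ref{A4}.
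\end{lemma}

\begin{proof}
By \cite{Aro,Str}, $X$ is a Feller process with a jointly continuous transition density
which has Gaussian upper and lower bounds, and
$\PP_x(\sup_{t\leq\delta}|X_t-x|\geq r)\leq Ce^{-r^2/(C\delta)}$. This gives
\ref{A1}--\ref{A3}. The functions $T_ng_n$ are weak solutions of
\[
 \partial_ru+\tfrac12\operatorname{div}(a_n\nabla u)=0,\qquad
 a_n(y):=a\big(x_n+\sqrt{\delta_n}\,y\big).
\]
The Harnack and H\"older estimates stated in~\ref{K2} also hold for such solutions,
with constants that are uniform in $n$~\cite{Mos}. They give the compactness
in~\ref{A4}. Now let $T_ng_n\to u$ locally uniformly along a subsequence. By
Caccioppoli's inequality, the gradients converge weakly in $L^2_{\mathrm{loc}}$. By the
vanishing mean oscillation, $a_n$ converges in $L^2_{\mathrm{loc}}$ to a constant
matrix $\bar a$ along a further subsequence. So $u$ is a smooth solution of
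$\partial_ru+\frac12\tr(\bar aD^2u)=0$, and $u\in\cS_\Lambda$ with $\Lambda$ depending
only on the bounds of~$a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas \ref{lem:nondiv} and~\ref{lem:div}, Theorem~\ref{thm:criterion} applies. The
coordinates of any spider martingale are therefore non-negative martingales, and they
vanish if they start at~$0$. This excludes Walsh Brownian motions with three or more
rays, and property~\eqref{eq:B} follows from Lemma~\ref{lem:honest}.
\end{proof}

\begin{remark}\label{rem:sharp}
The event $\Gamma$ in~\eqref{eq:B} cannot be omitted, as is shown by the last zero
before time $1$ of a coordinate of $W$.

As for the hypotheses, let $Z$ be a Walsh Brownian motion with equal weights on three
equiangular rays of the plane. It is a Markov solution of~\eqref{eq:sde} with $b=0$ and
a bounded $\sigma$ of rank one, so ellipticity is needed. Next, let $\beta$ be the
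martingale part of $|Z|$, and let $\iota_t\in\{1,2,3\}$ be the number of the ray of
$Z_t$, with $\iota_t=1$ at the vertex. The real martingale $X:=\int\iota\,d\beta$ is
uniformly elliptic. Its quadratic variation reveals $\iota$ at almost all times, hence
also $\beta$ and $Z$. So the Markov property is needed as well.

Vanishing mean oscillation is used only to place the blow-up limits in $\cS_\Lambda$.
We make no claim about divergence form operators with merely measurable coefficients.
\end{remark}

\appendix
\section{Splitting at an Honest Time}

The following implication is due to Barlow, \'Emery, Knight, Song and
Yor~\cite{BEKSY}. We include a proof which fits our definitions.

\begin{lemma}\label{lem:honest}
Let $\F_\infty$ be countably generated up to null sets. If every bounded spider
martingale starting at the origin vanishes, then \eqref{eq:B} holds.
\end{lemma}

\begin{proof}
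Let $L$ be honest, and let $\Gamma_1,\Gamma_2,\Gamma_3\in\F_{L+}$ be disjoint. Put
\[
 p_i:=\PP(\Gamma_i\,|\,\F_L),\qquad U_i:=\one_{\Gamma_i}\prod_{j\neq i}p_j,\qquad
 M^i_t:=\E\big(U_i\one_{\{L<t\}}\,\big|\,\F_t\big).
\]
Then $\E(U_i\,|\,\F_L)=p_1p_2p_3$ for every $i$. For $B\in\F_t$, the event
$B\cap\{L\geq t\}$ belongs to $\F_L$. Hence $M^i_t-M^j_t=\E(U_i-U_j\,|\,\F_t)$ is a
martingale.

As $L$ is honest, $H_L$ agrees on $\{L<t\}$ with an $\F_t$-measurable variable for
every progressive $H$. So the $\Gamma_i$ agree on $\{L<t\}$ with events
$\Gamma_i^t\in\F_t$, which may be chosen disjoint. Since $M^i_t=0$ outside
$\Gamma^t_i$, we have $M_t\in\T$ a.s. Thus $M^i=(M^i-M^j)^+$ has a c\`adl\`ag version,
and $M$ is a bounded spider martingale with $M_0=0$. By assumption $M=0$, and so
$p_1p_2p_3=0$ a.s.\ on $\{L<\infty\}$. The same holds on $\{L=\infty\}$, where
$p_i=\one_{\Gamma_i}$.

Up to null sets, $\F_{L+}$ is generated by one real variable $\xi$. We apply the above
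to the events $\{\xi\in I_i\}$, for all triples of disjoint intervals $I_i$ with
rational endpoints. It follows that the conditional law of $\xi$ given $\F_L$ is a.s.\
supported by two $\F_L$-measurable points $\xi^-\leq\xi^+$. Then \eqref{eq:B} holds
with $\Gamma:=\{\xi=\xi^+\}$.
\end{proof}

\end{document}
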